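\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\BB}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\OO}{\mathcal O}
\newcommand{\kil}{\mathfrak k}

\begin{document}

\title[The Heawood formula in all dimensions]{The Heawood formula for
covering type and minimal triangulations in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge3$ and let $M$ be a connected sum of $k$ bundles over the circle
with fibre $S^{d-1}$, orientable or not. We prove that, for all
sufficiently large $k$, the minimal number of vertices in a triangulation
of $M$ is exactly
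$\lceil\frac12(2d+3+\sqrt{1+4(d+1)(d+2)k}\,)\rceil$, and that this number
is also the covering type of $M$. This extends to every dimension the
theorems of Ringel, Jungerman--Ringel and Borghini--Minian on surfaces,
and answers a question of Lutz, Sulanke and Swartz. More generally, the
Heawood inequality of any closed connected PL-manifold becomes sharp after
enough handles are added. The lower estimate for the covering type comes
from infinitesimal rigidity, and the triangulations are constructed by
absorption.
\end{abstract}

\maketitle

\section{Introduction}

One of the few complete results on minimal triangulations concerns closed
surfaces. By the work of Ringel \cite{Ri} and Jungerman and Ringel
\cite{JR}, the least number of vertices needed for a surface of Euler
characteristic $\chi$ is, with three exceptions, the Heawood number
$\lceil\frac12(7+\sqrt{49-24\chi}\,)\rceil$. In this paper we prove the
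corresponding statement in every higher dimension, together with its
homotopy version.

We use the notation of Govc, Marzantowicz and Pave\v si\'c \cite{GMP}. For
a closed PL-manifold $M$, let $\Delta(M)$ and $\Delta^{PL}(M)$ be the least
numbers of vertices in a simplicial triangulation and in a PL-triangulation
of $M$. The \emph{covering type} $\ct(M)$ was defined by Karoubi and Weibel
\cite{KW} in terms of good covers. By \cite[Theorem 1.2]{GMP} it is the
least number of vertices of a simplicial complex homotopy equivalent to
$M$, so
$$\ct(M)\le\Delta(M)\le\Delta^{PL}(M).$$
Borghini and Minian \cite{BM} showed that the three numbers agree for all
closed surfaces except the orientable one of genus two. The problem of
finding conditions under which they agree for other closed manifolds was
raised in \cite{GMP}.

Heawood's inequality has a natural form in dimension $d$. Throughout the
paper we put
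$$q=d+1,\qquad h=\binom{d+2}{2}.$$
If a triangulation $K$ of a closed connected $d$-manifold has $n$ vertices
and $f_1$ edges, let $g(K)=f_1-qn+h$ (this number is usually called $g_2$).
The number of \emph{missing edges} of $K$, that is, of non-adjacent pairs
of vertices, equals
\begin{equation}\label{eq:missing}
\binom{n-q}{2}-g(K).
\end{equation}
Consequently $n\ge N_d(g(K))$, where
$$N_d(g)=\Big\lceil\tfrac12\big(2d+3+\sqrt{1+8g}\,\big)\Big\rceil$$
is the least $n>q$ with $\binom{n-q}{2}\ge g$. As in \cite{Wa,LSS}, let
$\Gamma(M)$ be the minimum of $g(K)$ over the PL-triangulations of $M$.
We obtain
\begin{equation}\label{eq:heawood}
\Delta^{PL}(M)\ge N_d(\Gamma(M)).
\end{equation}
For a surface $\Gamma=3(2-\chi)$, and this is Heawood's inequality. For
$d\ge3$, Novik and Swartz \cite{NS} proved Kalai's conjecture \cite{Ka}
that $\Gamma(M)\ge h\,b_1(M)$. Equality holds for connected sums of
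$S^{d-1}$-bundles over $S^1$, the analogues of spheres with handles.

Lutz, Sulanke and Swartz \cite[Question 6]{LSS} asked whether, in each
fixed dimension $d\ge3$, the resulting bound on the number of vertices is
sharp for all but finitely many of these connected sums. Let $k$ be the
number of summands. For $k=1$ the bound is attained by one of the two
bundles \cite{Ku} and not by the other \cite{BD1,CSS}. In dimension three,
ten further values $k\le14$ were settled in \cite{LSS}. Bagchi and Datta
\cite{BD2} attained the bound for $d=4$, $k=3$, Datta and Singh \cite{DS}
attained it for $k=d^2+5d+6$, and more examples were found by computer in
\cite{BDSS2}. These results concern finitely many manifolds in each
dimension. Our main theorem answers the question affirmatively, and shows
that no vertex can be saved by passing to a homotopy equivalent complex.

\begin{theorem}\label{thm:main}
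For every $d\ge3$ there is $k_0$ with the following property. If $k\ge k_0$
and $M$ is the connected sum of $k$ copies of $S^{d-1}\times S^1$, or of
$k$ copies of the non-orientable $S^{d-1}$-bundle over $S^1$, then
$$\ct(M)=\Delta(M)=\Delta^{PL}(M)=
\left\lceil\frac{2d+3+\sqrt{1+4(d+1)(d+2)k}}{2}\,\right\rceil.$$
\end{theorem}

The sphere to which the handles are attached can be replaced by an
arbitrary manifold. Write $M_k$ for the connected sum of $M$ with $k$
copies of $S^{d-1}\times S^1$.

\begin{theorem}\label{thm:stable}
Let $M$ be a closed connected PL-manifold of dimension $d\ge3$. For all
sufficiently large $k$,
$$\Delta^{PL}(M_k)=N_d(\Gamma(M_k))\le\ct(M_k)+1.$$
Moreover, $\ct(M_k)=\Delta(M_k)=\Delta^{PL}(M_k)$ for all but $O(\sqrt x)$
of the integers $k\le x$.
\end{theorem}

The construction uses the absorption method of design theory: one sets
aside a random reserve of edges, and prepares a structure that can take up
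whatever part of the reserve is left unused. This scheme goes back to
Keevash \cite{Ke} and to Barber, K\"uhn, Lo and Osthus \cite{BKLO}, and our
absorber is an omni-absorber in the sense of Delcourt and Postle
\cite{DP}. A decomposition of the complete graph into graphs of small
manifolds yields only a space that is pinched at every vertex. The
additional task here is to remove these singularities while keeping control
of the PL-type and of every single edge. We obtain no explicit value of
$k_0$.

Section 2 proves the lower estimate for the covering type of an arbitrary
closed manifold. Section 3 contains the construction. In Section 4 we
combine the two and give an application to tight triangulations.

\section{Rigidity estimates}

A complex homotopy equivalent to a manifold may have any dimension and
very singular links, so the inequality of Novik and Swartz does not apply
to it. We replace their argument by one that uses only a fundamental cycle
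and Poincar\'e duality. The use of rigidity for estimates of this kind is
due to Kalai \cite{Ka}.

Place the vertices $v$ of a graph at generic points $p_v\in\RR^q$. The
\emph{rigidity map} sends a family of vectors $w_v\in\RR^q$ to the function
$uv\mapsto\langle w_u-w_v,p_u-p_v\rangle$ on the edges. The elements of its
kernel are called \emph{flexes}. Let $\kil$ be the space of Killing fields
(infinitesimal isometries) of $\RR^q$; it has dimension $h$. The graph is
\emph{rigid} if every flex is the restriction of a Killing field. Complete
graphs are rigid, and a Killing field is determined by its values at $q$
affinely independent points.

We need two further facts. By Fogelsanger's theorem \cite{Fo}, if $d\ge3$
and a non-zero real simplicial $(d-1)$-cycle has inclusion-minimal support,
then the graph of that support is rigid in $\RR^d$. By Whiteley's cone
lemma \cite{Wh}, the cone over such a graph is rigid in $\RR^{d+1}$.

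\begin{theorem}\label{thm:lower}
Let $M$ be a closed connected manifold of dimension $d\ge3$, and let
$b_1(M)=\dim H^1(M;\RR)$. Then $\ct(M)\ge N_d(h\,b_1(M))$.
\end{theorem}

\begin{proof}
Let $K\simeq M$ be a simplicial complex with $n$ vertices, placed
generically in $\RR^q$. Since $H_d(K;\ZZ_2)\ne0$, we have $n>q$. The
cokernel of the rigidity map of the complete graph has dimension
$\binom n2-(qn-h)=\binom{n-q}2$. The cokernel $A$ of the rigidity map of
the graph of $K$ is a quotient of it. It therefore suffices to embed
$H^1(K;\kil)=H^1(K;\RR)\otimes\kil$ in $A$.

For $m\in\kil$ put
$$L_{uv}(m)=\langle m(p_u),p_u-p_v\rangle=\langle m(p_v),p_u-p_v\rangle.$$
A cocycle $\xi\in Z^1(K;\kil)$ defines the function
$\Phi\xi\colon uv\mapsto L_{uv}(\xi_{uv})$ on unoriented edges. If
$\xi_{uv}=m_v-m_u$, then $\Phi\xi$ is the image under the rigidity map of
the vectors $-m_u(p_u)$, and these vectors can be arbitrary. Thus $\Phi$
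maps the coboundaries onto the image of the rigidity map. It induces a map
$H^1(K;\kil)\to A$, and every class in its kernel has a representative
$\xi$ with $\Phi\xi=0$. Fix such a $\xi$.

For a vertex $v$, define vectors on the closed star of $v$ by
$w^v_u=\xi_{vu}(p_u)$, where $\xi_{vv}=0$. For an edge $uu'$ of the star,
the cocycle condition gives
$$\langle w^v_u-w^v_{u'},p_u-p_{u'}\rangle
=L_{uu'}(\xi_{vu}-\xi_{vu'})=-L_{uu'}(\xi_{uu'})=0.$$
So $w^v$ is a flex of the star. For every $d$-simplex $\sigma\ni v$ there
is then a unique $m(\sigma,v)\in\kil$ that agrees with $w^v$ on the
vertices of $\sigma$. By uniqueness,
\begin{equation}\label{eq:change}
m(\sigma,u)-m(\sigma,v)=\xi_{uv}\qquad(u,v\in\sigma).
\end{equation}

Let $\OO$ be the real local system on $K$ corresponding to the orientation
system of $M$, and let $\mu=\sum\mu_\sigma\sigma\in Z_d(K;\OO)$ represent
the fundamental class. Trivialize $\OO$ over the star of $v$. The terms of
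$\mu$ that contain $v$ form a cone $v*\lambda$, where $\lambda$ is a real
$(d-1)$-cycle in the link of $v$. Write $\lambda$ as a sum of cycles
$\lambda_i$ in the link with minimal supports. The graph of $v*\lambda_i$
is rigid, so $m(\sigma,v)$ is the same for all $d$-simplices $\sigma$ of
$v*\lambda_i$. No term of $\partial(v*\lambda_i)=\lambda_i$ contains $v$.
Summing over $i$, we find for every $(d-1)$-simplex $\rho\ni v$ that
\begin{equation}\label{eq:local}
\sum_{\sigma\supset\rho}[\sigma:\rho]\,\mu_\sigma\,m(\sigma,v)=0,
\end{equation}
where $[\sigma:\rho]$ is the incidence number.

Order the vertices, orient the simplices accordingly, and consider the
chain
$$c=\sum_\sigma\mu_\sigma\,m(\sigma,\min\sigma)\,\sigma
\in C_d(K;\OO\otimes\kil).$$
Let $v=\min\rho$. If we subtract \eqref{eq:local} from the coefficient of
$\rho$ in $\partial c$ and apply \eqref{eq:change}, we obtain
$\sum_{u<v}\mu_{u*\rho}\,\xi_{uv}$. This is the coefficient of $\rho$ in
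the cap product $\mu\frown\xi$. Hence $\mu\frown\xi=\partial c$, and
Poincar\'e duality implies $[\xi]=0$.
\end{proof}

\begin{example}
For the $3$-torus the theorem gives $\ct(T^3)\ge13$, while the method of
\cite{GMP} gives $11$. For $b_1=1$ it gives $2d+3$, which agrees with the
estimate of \cite[Theorem 3.5]{GMP} for a non-zero product of classes of
degrees $1$ and $d-1$.
\end{example}

\section{Upper estimates}

In this section $d\ge3$, and a \emph{complex} is a PL-triangulation of a
closed $d$-manifold, possibly disconnected. Its $d$-simplices are called
\emph{facets}. Each facet has $q$ vertices, and each vertex lies in at
least $q$ facets. We fix a complex $K_0$ that triangulates a connected
manifold $M$. The construction rests on four operations.

\begin{itemize}
\item[A)] \emph{Stacking.} Replace a facet by the cone over its boundary
with a new vertex.

\item[B)] \emph{Prism.} Let $\sigma=(a_1,\dots,a_q)$ and
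$\tau=(b_1,\dots,b_q)$ be disjoint ordered facets such that none of the $h$
pairs $a_ib_j$, $i\le j$, is an edge. Replace $\sigma$ and $\tau$ by the
staircase triangulation of $\partial\Delta_d\times[0,1]$, with facets
$$F_{i,l}=\{a_1,\dots,a_i,b_i,\dots,b_q\}\setminus\{a_l,b_l\}
\qquad(i\ne l).$$
The new edges are exactly the $h$ pairs above. Every new face contains one
of them, so the result is a complex. We have added a handle, or formed the
connected sum of two components.

\item[C)] \emph{Fusion.} Let $\sigma,\tau$ be disjoint ordered facets as
above. Assume that $a_q,b_q$ are non-adjacent and have no common neighbour,
and that no pair $a_ib_j$ with $i\le j<q$ is an edge. Then B) applies.
Afterwards the links of $a_q$ and $b_q$ intersect in the boundary of
$\{a_1,\dots,a_{q-1}\}$, which is the link of the edge $a_qb_q$. Contract
this edge. Because the link condition holds, the PL-type does not change
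\cite{Ne}. The net effect on the graph is to identify $a_q$ with $b_q$ and
to add the edges $a_ib_j$, $i\le j<q$. All old facets other than $\sigma$
and $\tau$ survive.

\item[D)] \emph{Flip.} Let $\alpha$ be a simplex with $q-2$ vertices.
Suppose that the complex contains the ball $\partial\alpha*(wyx\cup wyz)$
and that $xz$ is a missing edge. Replace this ball by
$\partial\alpha*(xzw\cup xzy)$, which has the same boundary. The PL-type is
unchanged, the edge $wy$ disappears, and the edge $xz$ appears.
\end{itemize}

If $M$ is orientable, we orient all complexes and require B) and C) to
respect the orientations. A transposition in either ordering changes
whether they do. The requirement can thus always be met when at most one
position in each ordering is prescribed. If $M$ is non-orientable no such
care is needed, since the two $S^{d-1}$-bundles over $S^1$ have the same
connected sum with $M$.

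The quantity $f_1-qf_0$, where $f_0$ counts vertices, equals $-h$ for
$\partial\Delta_{d+1}$. It is preserved by A) and D), and it increases by
$h$ under B) and C). This gives the following rule.

\begin{itemize}
\item[E)] A connected complex $K$ obtained by operations A)--D) from the
disjoint union of $K_0$ and copies of $\partial\Delta_{d+1}$ triangulates
$M_k$ for some $k$, and $g(K)=g(K_0)+hk$.
\end{itemize}

A system of \emph{anchors} in a complex assigns to each vertex a facet
containing it, distinct vertices receiving distinct facets. By Hall's
theorem, anchors can be chosen from any family of facets that covers each
vertex at least $q$ times.

Number the vertices of $K_0$ so that the last $q$ of them form a facet.
Let $K_0(n)$ be obtained by repeatedly stacking on the facet formed by the
last $q$ vertices, until there are $n$ vertices. Each vertex of $K_0(n)$
lies in at most $D$ facets, where $D=D(K_0)$ does not depend on $n$. Our
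first lemma provides a large supply of facets to which handles can later be
attached.

\begin{lemma}\label{lem:ports}
Let $n$ be large, let $m+1\le n/(5q^2D^2)$, and let $Q$ be a graph on the
vertices of $K_0(n)$ with maximum degree at most $n/(5qD)$. One can add
prisms to $K_0(n)$ in $m$ phases, creating no edge of $Q$, so that the
following hold.
\begin{enumerate}
\item All degrees remain at most $qD(m+1)$.
\item For each vertex $v$, each phase creates a facet containing $v$,
called a \emph{port owned by $v$}. Ports are distinct and are not removed.
Two ports owned by $v$ meet only in $v$, and each vertex lies in at most
$D$ ports of any one phase.
\item At every moment there is a system of anchors that covers each vertex
at most $D$ times.
\end{enumerate}
\end{lemma}

\begin{proof}
We maintain a family $\BB$ of facets that covers each vertex between $q$
and $D$ times; this gives (3). Initially $\BB$ consists of all facets. Its
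size, which will not change, is $dn-O(1)\ge5n/2$.

At the start of a phase choose anchors $\sigma_v\in\BB$. For each $v$ in
turn, choose a facet $\tau_v$ that belonged to $\BB$ at the start of the
phase and differs from all the anchors and from the facets $\tau_u$ already
chosen. We require that no vertex of $\tau_v$ is equal or adjacent, in the
current complex or in $Q$, to a vertex of $\sigma_v$. Add a prism between
$\sigma_v$ and $\tau_v$ with $a_1=v$. In $\BB$, replace these two facets by
$$F_{1,q}=\{a_1,b_1,\dots,b_{q-1}\},\qquad
F_{q,1}=\{a_2,\dots,a_q,b_q\},$$
which partition the same $2q$ vertices. Declare $F_{1,2}$ to be a port
owned by $v$. Its other vertices are new neighbours of $v$.

Each vertex takes part in at most $D$ prisms of a phase, and gains at most
$q$ neighbours in each. This proves (1) and (2). Finally, $\tau_v$ exists,
because the number of excluded facets is at most
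\[
2n+qD\Big(qD(m+1)+\frac{n}{5qD}+1\Big)<\frac{5n}2.\qedhere
\]
\end{proof}

Most edges of our triangulation will come from copies of one fixed complex,
which the same lemma supplies.

\begin{lemma}\label{lem:block}
There are constants $c_0,D_0$, depending only on $d$, with the following
property. For every $R$ there is an oriented complex $U_R$, obtained from
two copies of $\partial\Delta_{d+1}$ by stackings and prisms, whose graph
has chromatic number at most $c_0$, minimum degree at least $R$, and
degrees with greatest common divisor $1$. It has a system of anchors
covering each vertex at most $D_0$ times.
\end{lemma}

\begin{proof}
Put $D_0=D(\partial\Delta_{d+1})$ and $c_0=5qD_0$. Apply Lemma
\ref{lem:ports} to $\partial\Delta_{d+1}$, with $m=R+1$ and $n$ large, and
let $Q$ join the vertices whose numbers are congruent modulo $c_0$. Before
the prisms are added, the numbers of adjacent vertices differ by at most
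$q$. The residues modulo $c_0$ therefore form a proper colouring
throughout.

Let $U_R$ be the disjoint union of the complexes obtained just before and
just after the last prism. In both, each vertex owns at least $R$ ports and
so has degree at least $R$. The last prism raises the degree of its vertex
$a_q$ by exactly one, so two of the degrees in $U_R$ are consecutive
integers.
\end{proof}

We shall use the following theorem of Glock, K\"uhn, Lo, Montgomery and
Osthus \cite{GKLMO}. It combines their bound on the decomposition threshold
with the results of Yuster \cite{Yu} and Montgomery \cite{Mo} on
approximate and fractional decompositions. It matters to us that $\eta$
depends only on the chromatic number.

\begin{theorem}\label{thm:decomp}
For every $c$ there is $\eta>0$ such that the following holds for every
graph $F$ of chromatic number at most $c$ and all $n\ge n_0(F)$. Let $G$ be
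a graph on $n$ vertices with minimum degree at least $(1-\eta)n$. If the
number of edges $e(F)$ divides $e(G)$, and the greatest common divisor of
the degrees of $F$ divides every degree of $G$, then the edges of $G$ can
be partitioned into copies of $F$.
\end{theorem}

The next lemma removes the singularities that arise when many complexes
share their vertices. Let $K$ be a complex with vertex set $V$, $|V|=n$,
and let $X$ be a graph on $V$. Call a family $\PP$ of facets of $K$
\emph{$\gamma$-rich for $X$} if
\begin{itemize}
\item[(i)] each vertex lies in at most $n$ members of $\PP$;
\item[(ii)] each vertex $v$ lies in at least $\gamma n$ members that
pairwise meet only in $v$;
\item[(iii)] for each $T\subset V$ with $|T|\le2q$, there are at least
$\gamma n^2$ members all of whose vertices are adjacent in $X$ to all
vertices of $T$.
\end{itemize}
A labelling of the vertices of a graph by elements of $V$ is
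\emph{harmonious} if the ends of every edge have different labels and
different edges receive different pairs of labels.

\begin{lemma}\label{lem:fusion}
For all $\gamma,\beta>0$ there is
$\varepsilon=\varepsilon(\gamma,\beta,d)>0$ such that the following holds
for large $n$. Let $K$ and $X$ be as above, and let $\PP$ be $\gamma$-rich
for $X$. Let $U$ be another complex, with a system of anchors and a
harmonious labelling $\ell$. Assume that the graphs of $K$, $X$ and
$\ell(U)$ are pairwise edge-disjoint, and that each label occurs in at most
$\varepsilon n$ anchors.

Then prisms and fusions transform $K\sqcup U$ into a complex with vertex
set $V$, each vertex of $U$ being identified with its label. Its graph is
the union of the graphs of $K$ and $\ell(U)$ and of a subgraph of $X$ of
maximum degree at most $\beta n$. All facets other than anchors and members
of $\PP$ survive.
\end{lemma}

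\begin{proof}
Label each vertex of $K$ by itself. We treat the vertices of $U$ one at a
time, keeping the labelling of the whole complex harmonious. There are at
most $\varepsilon n^2$ steps.

Consider a vertex $u$ with label $v$ and anchor $\tau$. Choose unused
members $\sigma,\rho$ of $\PP$ such that $\sigma\cap\ell(\tau)=\{v\}$ and
every vertex of $\rho$ is joined to every vertex of
$T=\sigma\cup\ell(\tau)$ by an unused edge of $X$. In particular
$\rho\cap T=\emptyset$. Add a prism between $\sigma$ and $\rho$ with
$a_1=v$. Its facet $F_{1,q}$ consists of $v$ and $q-1$ vertices of $\rho$.
Now perform a fusion between this facet and $\tau$, with $v$ and $u$ in the
last positions. These two vertices have the same label, so they are
non-adjacent and have no common neighbour. The edges created by the two
operations carry distinct unused pairs from $X$. Thus both operations are
allowed and the labelling stays harmonious.

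It remains to choose $\sigma$ and $\rho$. The \emph{load} of an element of
$V$ is the number of previous steps in which it belonged to $T\cup\rho$.
Call it \emph{heavy} if its load is at least $\sqrt\varepsilon\,n$, and put
$\lambda=3\sqrt\varepsilon$. The total load is at most $3q\varepsilon n^2$,
so at most $q\lambda n$ vertices are heavy. We require that
$\sigma\setminus\{v\}$ and $\rho$ contain no heavy vertex. A heavy vertex
then gains load only through anchors, so all loads are at most
$\sqrt\varepsilon\,n+1+\varepsilon n\le\lambda n$. The used part of $X$ has
maximum degree at most $2q\lambda n$.

Among the members given by (ii), at most $\lambda n$ have been used, at
most $q\lambda n$ contain a heavy vertex other than $v$, and at most $q$
meet $\ell(\tau)\setminus\{v\}$. So $\sigma$ exists if $\varepsilon$ is
small. Among the members given by (iii), at most $2\varepsilon n^2$ have
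been used. By (i), at most $(q+4q^2)\lambda n^2$ of them contain a heavy
vertex or a vertex joined to $T$ by a used edge of $X$. So $\rho$ exists if
$\varepsilon$ is small. We also choose $\varepsilon$ so that
$2q\lambda\le\beta$.
\end{proof}

We come to the main result of the section. It says that handles can be
added until fewer than $h$ edges are missing.

\begin{theorem}\label{thm:upper}
Let $n$ be sufficiently large in terms of $K_0$. If
$$0\le\binom{n-q}{2}-g(K_0)-hk\le n,$$
then $M_k$ has a PL-triangulation with $n$ vertices.
\end{theorem}

\begin{proof}
Let $V$ be the vertex set of $K_0(n)$.

\smallskip
\emph{Step 1: the absorber.}
We use two kinds of spheres, each with some marked facets. A \emph{socket}
is a copy of $\partial\Delta_{d+1}$ with one marked facet. A \emph{switch}
is the boundary of the union of the two $(d+1)$-simplices
$\alpha\cup\{w,y,x\}$ and $\alpha\cup\{w,y,z\}$, in which we mark the
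facets of the ball $\partial\alpha*(wyx\cup wyz)$. It is obtained from
$\partial\Delta_{d+1}$ by one stacking, and $xz$ is a missing edge. In both
spheres every vertex lies in an unmarked facet. Stack on unmarked facets
until every vertex lies in at least $q$ unmarked facets; a newly created
vertex has this property at once. Then choose unmarked anchors. We keep the
names socket and switch for these enlarged spheres.

Given a graph $X$ on $V$, list its edges in any order. Before each of them
insert $h-1$ pairs of new symbols, all these symbols being distinct, and
let $Y$ be the set of inserted pairs. Call a set of $h$ terms of the list a
\emph{packet} if it lies within $2h$ consecutive terms and contains at most
one edge of $X$. The pairs in a packet are disjoint, and each term belongs
to a bounded number of packets. The list has the following property.
\begin{itemize}
\item[$(*)$] For every $L\subset X$, any $h$ consecutive terms of the
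sublist $Y\cup L$ form a packet.
\end{itemize}
Indeed, two edges of $X$ are always separated by at least $h-1$ terms of
$Y$, none of which is omitted.

For each packet $S$ take new symbols $a_1,\dots,a_q,b_1,\dots,b_q$ and two
sockets with marked facets $\sigma_S=(a_1,\dots,a_q)$ and
$\tau_S=(b_1,\dots,b_q)$. Orient the sockets so that the prism between
these ordered facets respects the orientations. Match the $h$ pairs
$a_ib_j$, $i\le j$, with the members of $S$. For each matched couple take a
switch in which $wy=a_ib_j$ and $xz$ is the member of $S$. All remaining
vertices of the sockets and switches are new symbols, each used in only one
sphere.

The graphs of all these spheres are pairwise edge-disjoint, because the
pairs in a packet are disjoint. They contain no pair from $Y$ and no pair
of elements of $V$. Let $W$ be the set of all new symbols, and let $Z$ be
the graph on $V\cup W$ formed by $Y$ and the edges of the spheres. There is
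a constant $C=C(d)\ge1$ such that $|W|\le Ce(X)$, each element of $W$ lies
in at most $C$ edges of $Z$ and at most $C$ anchors, and each $v\in V$ lies
in at most $C\deg_X(v)$ edges of $Z$ and at most that many anchors.

\smallskip
\emph{Step 2: ports and the reserve.}
Let $\eta$ be given by Theorem \ref{thm:decomp} for $c=c_0$, and put
$$\beta=\min\Big\{\frac\eta2,\frac1{5qD},\frac1{4C}\Big\},\qquad
\delta=\frac{\beta}{10qD},\qquad m=\lfloor\delta n\rfloor.$$
Apply Lemma \ref{lem:ports} with $2m$ phases and $Q$ empty. We obtain a
complex $K_1$ on $V$ of maximum degree at most $\beta n/4$. Let $\PP_1$ and
$\PP_2$ be the ports from the first and the last $m$ phases. Each family
has $nm$ members and covers each vertex at most $Dm\le n$ times.

Let $G$ be any graph on $V$ of maximum degree at most $\beta n$. A set $T$
with $|T|\le2q$, together with its neighbours in $G$, has at most
$2q(\beta n+1)\le n/(2D)$ elements, and so meets at most half of the
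members of $\PP_i$. Hence
\begin{itemize}
\item[$(**)$] $\PP_1$ and $\PP_2$ are $\delta/3$-rich for the complement of
$G$.
\end{itemize}

Fix a constant $p>0$ with
$$(2+5C^2)p\le\beta/4,\qquad 5C^2p\le\varepsilon(\delta/3,\beta/4,d).$$
Form $X$ by choosing each missing edge of $K_1$ independently with
probability $p$. With probability tending to one, $X$ has maximum degree at
most $2pn$ and at least $n$ edges.

For a fixed $T$ with $|T|\le2q$, count the members of $\PP_2$ that are
completely joined to $T$ in $X$. By $(**)$ the expected count is at least
$p^{2q^2}\delta n^2/3$. The count is a function of the independent events
``$w$ is adjacent in $X$ to all of $T$'', $w\in V\setminus T$, and each
event affects it by at most $n$. By the bounded differences inequality, it
is at least $p^{2q^2}\delta n^2/4$ with probability $1-e^{-\Omega(n)}$.
There are only polynomially many sets $T$. We may therefore fix $X$ so
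that, in addition, $\PP_2$ is $2\gamma$-rich for $X$, where
$\gamma=p^{2q^2}\delta/8$.

\smallskip
\emph{Step 3: inserting the absorber.}
Construct $Z$ from this graph $X$; then $|W|\le Cpn^2$. We extend the
identity of $V$ to a harmonious labelling $\ell$ of $Z$ that uses no edge
of $K_1\cup X$. Label the elements $w\in W$ one at a time, avoiding
\begin{itemize}
\item labels already given to at least $2Cpn$ elements of $W$;
\item labels equal or adjacent to the label of a labelled neighbour of $w$,
where adjacency refers to $K_1$, $X$ and the pairs used so far;
\item labels of labelled vertices that have a common neighbour with $w$ in
$W$.
\end{itemize}
The first rule ensures that each label occurs in at most
$2Cpn+C(2Cpn+1)\le5C^2pn$ edges of $Z$, and in at most that many anchors.
So the graph in the second rule has maximum degree at most $\beta n/2$.
The rules exclude at most $n/2+C(\beta n/2+1)+C^2<n$ labels. By the third
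rule the labelled neighbours of $w$ have distinct labels, and the second
rule then shows that the labelling is as required. From now on we regard
$Y$ as a graph on $V$ by means of $\ell$.

Let $U$ be the disjoint union of all sockets and switches, with the
labelling induced by $\ell$. Apply Lemma \ref{lem:fusion} to $K_1$, $U$ and
$\PP_1$, with the complement of $K_1\cup X\cup\ell(Z)$ as the graph of
available edges. This is allowed by $(**)$ and the choice of $p$. We obtain
a complex $K_2$ on $V$ that contains $\PP_2$ and all the marked facets. The
graphs of $K_2$, $X$ and $Y$ are edge-disjoint, and their union has maximum
degree at most $\beta n$.

\smallskip
\emph{Step 4: covering the other pairs.}
Choose a constant $R$ with $D_0/R\le\varepsilon(\gamma,1,d)$, and let $F$
be the graph of the complex $U_R$ of Lemma \ref{lem:block}. The complement
$G$ of $K_2\cup X\cup Y$ has minimum degree at least $(1-\eta)n$. Move
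fewer than $e(F)$ edges from $X$ to $G$ so that $e(F)$ divides $e(G)$, and
let $X'$ be the rest of $X$. This changes each count in (iii) by $O(n)$, so
$\PP_2$ is $\gamma$-rich for $X'$.

By Theorem \ref{thm:decomp}, $G$ decomposes into copies of $F$. In other
words, $G$ is the image of a harmonious labelling of a disjoint union of
copies of $U_R$. A label occurs in at most $n/R$ copies, and hence in at
most $D_0n/R$ anchors. Apply Lemma \ref{lem:fusion} to this union, with
$K_2$, $\PP_2$ and $X'$. We obtain a complex $K_3$ on $V$ that still
contains all the marked facets, and whose set of missing edges is $Y\cup L$
for some $L\subset X$.

\smallskip
\emph{Step 5: absorption.}
By $(*)$ we can split $Y\cup L$ into packets and a remainder of fewer than
$h$ pairs. For one of these packets $S$, perform the flip in each of its
$h$ switches. The pairs of $S$ become edges, and the pairs $a_ib_j$,
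$i\le j$, become missing. The facets $\sigma_S$ and $\tau_S$ are disjoint,
since in $Z$ any $a_i$ and $b_j$ are adjacent or have the common neighbour
$a_1$, and thus have different labels. We can therefore add the prism
between $\sigma_S$ and $\tau_S$. It respects the orientations by Step 1,
and it restores the edges $a_ib_j$. Altogether we have added exactly the
$h$ edges of $S$, and the marked facets of the other packets are untouched.

Treat the packets one after another. The number of missing edges starts at
a value of at least $|Y|\ge n$ and decreases in steps of $h$ until it is
less than $h$. Each of these complexes has vertex set $V$ and is connected,
as it contains the graph of $K_0(n)$. By E) and \eqref{eq:missing}, it
triangulates some $M_{k'}$ and has $\binom{n-q}2-g(K_0)-hk'$ missing edges.
Every $k$ in the statement therefore occurs as one of the values $k'$.
\end{proof}

\section{Connected sums}

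We first record a simple observation. For large $n$, the last facet of
$K_0(n)$ is joined by no edge to any surviving facet of $K_0$. We can add
a prism between two such facets, with either choice of orientation. This
shows that
\begin{equation}\label{eq:sub}
\Gamma(M_{k+1})\le\Gamma(M_k)+h,
\end{equation}
and that the non-orientable $S^{d-1}$-bundle over $S^1$ has a
PL-triangulation with $g=h$. Note also that $n=N_d(g)$ satisfies
\begin{equation}\label{eq:gap}
0\le\binom{n-q}2-g\le n.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The number in the statement is $n=N_d(hk)$. Since $b_1(M)=k$, Theorem
\ref{thm:lower} gives $\ct(M)\ge n$. For the upper estimate we use Theorem
\ref{thm:upper} and \eqref{eq:gap}. In the orientable case take
$K_0=\partial\Delta_{d+1}$ and $k$ handles. In the non-orientable case take
for $K_0$ a triangulation of the non-orientable bundle with $g(K_0)=h$, and
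$k-1$ handles. In both cases $\Delta^{PL}(M)\le n$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
The integers $\Gamma(M_k)-hk$ are non-increasing by \eqref{eq:sub}, and
non-negative by \cite{NS}. So they are equal to a constant $c\ge0$ for all
$k\ge k_1$. Let $K_0$ be a PL-triangulation of $M_{k_1}$ with
$g(K_0)=hk_1+c$. For large $k$, Theorem \ref{thm:upper} and \eqref{eq:gap}
give $\Delta^{PL}(M_k)\le N_d(hk+c)$, so equality holds in
\eqref{eq:heawood}. Together with Theorem \ref{thm:lower} this yields
$$N_d(hk)\le\ct(M_k)\le\Delta(M_k)\le\Delta^{PL}(M_k)=N_d(hk+c).$$
The difference of the outer terms is the number of integers $n>q$ with
$hk\le\binom{n-q}2<hk+c$. It is at most one for large $k$. Each $n$ is
counted for at most $c$ values of $k$, and only $O(\sqrt x)$ values of $n$
occur for $k\le x$.
\end{proof}

A triangulation of a closed connected $d$-manifold $M$ with $n$ vertices is
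\emph{tight-neighborly} if $\binom{n-q}2=h\dim H^1(M;\ZZ_2)$. Such
triangulations have a complete graph, and they are the analogues of
triangular embeddings of complete graphs in surfaces. They are
\emph{tight}: the inclusion of every induced subcomplex is injective in
homology with coefficients in $\ZZ_2$ (see \cite{Ef} for $d\ge4$ and
\cite{BDSS1} for $d=3$).

\begin{corollary}
Let $d\ge3$ and let $n$ be sufficiently large. A tight-neighborly
triangulated $d$-manifold with $n$ vertices exists if, and only if,
$(d+1)(d+2)$ divides $(n-d-1)(n-d-2)$. In that case there are both
orientable and non-orientable examples.
\end{corollary}

\begin{proof}
The condition is necessary by definition. If it holds, apply Theorem
\ref{thm:main} with $k=\binom{n-q}2/h$.
\end{proof}

\begin{example}
In dimension three, a connected sum of $k$ bundles over $S^1$ with fibre
$S^2$ has covering type and minimal number of vertices equal to
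$\lceil\frac12(9+\sqrt{1+80k}\,)\rceil$ for all large $k$. Bagchi, Datta
and Spreer \cite{BDS} showed that a closed $3$-manifold with a tight
triangulation must be such a sum, with $k\ge0$ and $80k+1$ a perfect
square. By the corollary, all but finitely many of these manifolds do have
one.
\end{example}

\end{document}
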